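\documentclass[journal,10pt]{IEEEtran}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mythm}{Theorem}
\newtheorem{myprop}{Proposition}
\newtheorem{mycor}{Corollary}
\newtheorem{mylem}{Lemma}
\theoremstyle{definition}
\newtheorem{mydef}{Definition}
\newcommand{\W}{\mathsf{W}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\Hb}{H_{\rm b}}
\newcommand{\Pe}{P_{\rm err}}

\begin{document}
\title{Approaching the Capacity of any DMC in Linear Time, and the Price of Polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every discrete memoryless channel and every small $\eta\ge N^{-1/2}$, we construct codes of blocklength $N$ with error probability at most $2^{-N\eta^2}$ and gap to capacity $\eta^{1-O(1/\log\log(1/\eta))}$. Encoding and decoding take $O(N)$ word operations, with a constant that depends only on the channel. The codes are found in randomized polynomial time. Codes of unrestricted complexity attain a gap of order $\eta$, and we show that the remaining factor is inherent in polarization. With kernels of size at most $L$, successive decoding forces a gap $\eta^{1-\Omega(1/\log L)}$, whatever outer codes are used. In particular, the best scaling exponent of polar codes with $\ell\times\ell$ kernels is $2+\Theta(1/\log\ell)$.
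\end{abstract}

\section{Introduction}
\IEEEPARstart{P}{olarization} gives codes that approach capacity with $O(N\log N)$ operations per block of length $N$~\cite{arikan}. Sutter, Renes, Dupuis and Renner~\cite{srdr} showed that it can also produce the nonuniform inputs needed on a general discrete memoryless channel (DMC). Their error probability is $2^{-N^\beta}$ for $\beta<\frac14$, which Honda and Yamamoto~\cite{hy} improved to $\beta<\frac12$.

Later work asks how fast the gap to capacity and the error probability can vanish together. On a channel of positive dispersion, the best possible gap at error probability $2^{-N\eta^2}$ has order $\eta$~\cite{ppv,aw}. Large kernels bring polar codes close to this limit, as shown for the erasure channel in~\cite{fhmv} and for symmetric channels in~\cite{gry}. For general DMCs the strongest result we know is that of Wang and Duursma~\cite{wd}. For fixed $\pi,\rho>0$ with $\pi+2\rho<1$, they obtain error probability $\exp(-N^\pi)$, gap $N^{-\rho}$ and complexity $O(N\log N)$. Wang~\cite{wang} lowers the complexity to $O(N\log\log N)$, but only at error probability $\exp(-(\log N)^{O(1)})$. Linear time is known when the gap is fixed~\cite{gi,bz}. Those constructions decode an inner code by exhaustive search and do not reach polynomially small gaps.

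Here we obtain linear time over the whole range. For any DMC of capacity $C$ and all small $\eta\ge N^{-1/2}$, our codes have rate $R$ and average error probability $\Pe$ satisfying
\begin{equation}\label{eq:main}
C-R\le \eta^{\,1-c/\log\log(1/\eta)},\qquad \Pe\le 2^{-N\eta^2}.
\end{equation}
They are encoded and decoded in time $cN$, where $c$ depends only on the channel (Theorem~\ref{thm:main}).\footnote{Time is the worst-case number of operations of a random-access machine with words of $\Theta(\log N)$ bits. Arithmetic, bitwise operations and memory accesses have unit cost. The machine is given a precomputed description of the code, which occupies $O(N)$ words.}

One would like to replace the gap in~\eqref{eq:main} by $O(\eta)$. We do not achieve this, and whether any polynomial-time code does so remains open. We prove that polar codes with successive decoding cannot, even with arbitrary outer codes. Kernels of size at most $L$ force a gap $\eta^{1-\Omega(1/\log L)}$ (Theorem~\ref{thm:converse}). Our kernels have size $O(\log(1/\eta))$, so the correction in~\eqref{eq:main} has the right order for this architecture.

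The construction combines several known devices. As in~\cite{srdr,arikan10}, the channel code is derived from source coding with side information. Random kernels were analyzed in~\cite{fhmv,gry,wd}, and choosing a separate kernel for each synthetic channel goes back to~\cite{yb}. Pruning is taken from~\cite{prune,wang}. Outer codes were attached to polar codes in~\cite{bje,mah}, and ours are expander codes~\cite{ss}.

The main new estimate is that the potential $1/\log(8/\delta)$, where $\delta$ is the distance of a conditional entropy from $\{0,1\}$, contracts by $O(\ell^{-1/2})$ under a random kernel of size $\ell$. No logarithmic factor is lost. We can then use kernels of sizes $2,3,4,\dots$, because the fraction of unpolarized bits falls faster than the cost of a kernel rises. The converse rests on a simple tension. The information densities of the synthetic channels add up to a nearly Gaussian variable, but none of the many channels that share its fluctuation can follow it closely.

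Section~\ref{sec:kernels} analyzes one polarization step. Sections~\ref{sec:shaper} and~\ref{sec:scheme} define the shaper and the code, and Sections~\ref{sec:rate}--\ref{sec:eff} bound its rate, error probability and complexity. Section~\ref{sec:converse} proves the converse. Section~\ref{sec:comp} compares the scheme with earlier ones, and Section~\ref{sec:disc} lists what remains open.

\section{Polarization with Random Kernels}\label{sec:kernels}
Logarithms are to base two, $\Hb$ is the binary entropy, and $x^i=(x_1,\dots,x_i)$. Constants in this section are absolute.

A \emph{source} $V=(X,S)$ consists of a uniform bit $X$ and finite side information $S$. Write $p=\Pr[X=1|S]$ and $\imath=-\log P(X|S)$, and let
\[
h=\E\,\imath=H(X|S),\quad \sigma^2=\operatorname{Var}\imath,\quad \delta=\min\{h,1-h\}.
\]
A \emph{kernel} of size $\ell$ is a bijection of $\{0,1\}^\ell$. Applied to $\ell$ independent copies of $V$, it maps $X^\ell$ to $U^\ell$. The \emph{children} of $V$ are the sources $V_j=(U_j,(S^\ell,U^{j-1}))$, whose parameters carry the subscript $j$. The chain rule gives
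\begin{equation}\label{eq:chain}
\Sigma:=-\log P(X^\ell|S^\ell)=\sum_{j=1}^\ell\imath_j,\qquad \sum_{j=1}^\ell h_j=\ell h .
\end{equation}

\begin{mylem}\label{lem:mom}
Every source satisfies $h(1-h)\le\sigma^2=O(\delta^{3/4})$ and $\E\,\imath^4=O(1)$. There is a constant $c_1$ such that $\log\E\,2^{\lambda(\imath-h)}\le c_1\delta^{3/4}\lambda^2$ for $|\lambda|\le\frac18$.
\end{mylem}
\begin{IEEEproof}
Let $0<x\le\frac12$ and $y=1-x$. Then $x\log\frac1x\ge y\log\frac1y$, since the difference is concave and vanishes at $0$ and $\frac12$. Also $\log\frac1{2x}\ge\log 2y\ge0$. Multiplying these inequalities shows $\E[\imath(\imath-1)|S]\ge0$. Hence $\sigma^2\ge h-h^2$.

For fixed $k$ we have $\E[\imath^k2^{\imath/2}]=O(1)$, because $\sqrt x\log^k\frac1x$ is bounded. Let $a\in\{0,1\}$ satisfy $|h-a|=\delta$. We claim that
\begin{equation}\label{eq:second}
\E\big[(\imath-a)^2\,2^{|\imath-a|/8}\big]=O(\delta^{3/4}).
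\end{equation}
If $a=0$, H\"older's inequality bounds the left side by $h^{3/4}\,\E[\imath^52^{\imath/2}]^{1/4}$. If $a=1$, the expectation given $S$ is bounded, and it is $O((1-2p)^2)$ near $p=\frac12$. It is therefore $O(1-\Hb(p))$, which averages to $O(\delta)$. The remaining assertions follow from~\eqref{eq:second} and $e^y\le1+y+\frac12y^2e^{|y|}$, with $y=\lambda(\imath-a)\ln2$.
\end{IEEEproof}

We measure polarization by
\[
\psi=1/\log(8/\delta),
\]
with $\psi=0$ if $\delta=0$. The function $1/\log(8/x)$ is increasing and concave on $[0,1]$.

\begin{mylem}\label{lem:kernel}
There is a constant $c_2\ge1$ with the following property. Let $\ell\ge2$ and $U^\ell=X^\ell G$, where $G$ is a uniformly random invertible binary matrix. Then for every source,
\begin{align}
\E_G\textstyle\sum_j\psi_j&\le c_2\sqrt\ell\,\psi,\label{eq:k1}\\
\E_G\textstyle\sum_j\psi_j^{1/4}&\le c_2\,\ell^{3/4}.\label{eq:k2}
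\end{align}
\end{mylem}
\begin{IEEEproof}
We may assume $\delta>0$. Put $\bar h_j=\E_Gh_j$. This is nonincreasing in $j$, because the columns of $G$ are exchangeable and conditioning reduces entropy.

Two distinct words give the same $U^k$ with probability at most $2^{-k}$. For fixed $(X^\ell,S^\ell)$ we thus have $\E_GP(U^k|S^\ell)\le2^{-\Sigma}+2^{-k}$. Jensen's inequality and~\eqref{eq:chain} give
\begin{align*}
\textstyle\sum_{j>k}\bar h_j&\le\E\log(1+2^{\Sigma-k}),\\
\textstyle\sum_{j\le k}(1-\bar h_j)&\le\E\log(1+2^{k-\Sigma}).
\end{align*}
Fix $j$, and suppose that $u=|j-\ell h|\ge4$. If $j>\ell h$, use the first bound with $k=\lceil\ell h+u/2\rceil$. Otherwise use the second with $k=\lfloor\ell h-u/2\rfloor$. By monotonicity, at least $u/4$ terms of the sum are at least $\E_G\delta_j$. Now use $\log(1+2^x)\le2^{1+\lambda x}/\lambda$ and Lemma~\ref{lem:mom} with
\[
\lambda=\min\big\{\tfrac18,\;u/(4c_1\ell\delta^{3/4})\big\}.
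\]
This gives $\E_G\delta_j\le\frac8{\lambda u}2^{-\lambda u/4}$. By concavity, $\E_G\psi_j\le4/(\lambda u)$. Hence, for all $j$,
\begin{equation}\label{eq:tail}
\E_G\psi_j=O\big(\min\{1,\;u^{-1}+\ell\delta^{3/4}u^{-2}\}\big).
\end{equation}
Since $u\le\ell$, the right side is $O(\min\{1,\ell/u^2\})$. Taking fourth roots, using Jensen's inequality and summing proves~\eqref{eq:k2}. Summing~\eqref{eq:tail} itself gives $O(\log\ell+\sqrt\ell\,\delta^{3/8})$. This proves~\eqref{eq:k1} when $\delta\ge\ell^{-4}$, for then $\psi\ge1/(3+4\log\ell)$.

Suppose now that $\delta<\ell^{-4}$. We use the distance bounds familiar from~\cite{wd}. If $h=\delta$, let $\mathcal L_j$ be the space of words $x$ for which the first $j-1$ coordinates of $xG$ vanish. If $h=1-\delta$, let $\mathcal L_j$ be the span of the first $j$ columns of $G$. Let $D_j$ be the minimum distance of $\mathcal L_j$. For $0\le z\le\sqrt\delta$ we have $\ell z\le\delta^{1/4}\le\frac12$, so
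\begin{equation}\label{eq:enum}
\sum_{x\in\mathcal L_j\setminus0}z^{|x|}\le\sum_{k\ge D_j}(\ell z)^k\le2\delta^{D_j/4}.
\end{equation}

In the first case take $z=2\E\sqrt{p(1-p)}\le\sqrt h$. By the Bhattacharyya bound, \eqref{eq:enum} bounds the probability of misestimating $X^\ell$ from $(S^\ell,U^{j-1})$. Fano's inequality and $\Hb(x)\le2\sqrt x$ give $h_j\le3\delta^{D_j/8}$.

In the second case take $z=\E(1-2p)^2\le2\delta\le\sqrt\delta$. Entropy is at least collision entropy, so Parseval's identity gives
\[
1-h_j\le j-H(U^j|S^\ell)\le2\sum_{x\in\mathcal L_j\setminus0}z^{|x|}\le4\delta^{D_j/4}.
\]
In both cases $\psi_j\le16\psi/D_j$.

A fixed nonzero word lies in $\mathcal L_j$ with probability at most $2^{-r}$, where $r=j-1$ or $r=\ell-j$, respectively. At most $(\ell+1)^k$ words have weight at most $k$. For $r\ge1$, taking $k=r/(2\log(\ell+1))$ yields
\[
\E_G[1/D_j]\le2^{-r/2}+2\log(\ell+1)/r.
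\]
Thus $\sum_j\E_G[1/D_j]=O(\log^2\ell)=O(\sqrt\ell)$, proving~\eqref{eq:k1}.
\end{IEEEproof}

\section{Shaper and Binary Subchannels}\label{sec:shaper}
Fix a DMC $\W:\mathcal X\to\mathcal Y$ with capacity $C>0$. Through Section~\ref{sec:eff}, constants may depend on $\W$, the parameter $\eta$ is sufficiently small, and $N\ge\eta^{-2}$. Set
\[
m=\lceil\log(1/\eta)\rceil,\qquad\theta=\eta^{10},\qquad T=\lceil N\eta^2\rceil,
\]
and let $K$ be the least integer with $K!\ge\eta^{-2}$. Then $K=O(m/\log m)$ and $m\le K^2$. In particular, every fixed power of $m$ is $2^{O(K)}$, and $2^{O(K)}=\eta^{-o(1)}$.

Gallager's shaper~\cite[p.~208]{gallager} would spend $m$ coded bits on each input letter. To bring this down to a constant, we read bits only as they are needed, as in the interval algorithm~\cite{hh}.

Choose an input distribution whose probabilities are multiples of $2^{-m}$ and for which $I(X{:}Y)\ge C-O(m\eta)$. Rounding an optimal distribution gives one. Partition $[0,1)$ into intervals, one per letter, with these probabilities as lengths.

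\begin{mydef}
A bit string is \emph{undecided} if the dyadic interval it names is not contained in one interval of the partition. The \emph{shaper} reads bits $B_1,B_2,\dots$ while the string is undecided, and then outputs the letter it has reached.
\end{mydef}

At most $m$ bits are read, and fewer than $|\mathcal X|$ strings of each length are undecided. With uniform bits, the $i$th bit is therefore read with probability $\omega_i\le|\mathcal X|2^{1-i}$. We ignore indices with $\omega_i=0$. Let $V^{(i)}$ be the source $(B_i,(B^{i-1},Y))$, conditioned on $B_i$ being read. Its side information takes at most $q=|\mathcal X||\mathcal Y|$ values. Unread bits carry no information about $Y$, so the chain rule gives
\begin{equation}\label{eq:levels}
I(X{:}Y)=\sum_{i=1}^m\omega_i\big(1-h(V^{(i)})\big).
\end{equation}

We use the shaper on $N_0$ channel inputs, where $N_0\in[N/2,N]$ is fixed below. It works in $m$ rounds. In round $i$, the positions that are still undecided read, in order, the bits of a string $\mathbf B_i$ of length $\lfloor\omega_iN_0+m\eta N\rfloor$. If the number of such positions differs from $\omega_iN_0$ by more than $m\eta N$, the encoder aborts and sends an arbitrary word. The first
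\[
N_i=\max\{0,\lfloor\omega_iN_0-m\eta N\rfloor\}
\]
bits of $\mathbf B_i$ are produced by a polar encoder. The others are \emph{frozen}, that is, fixed in advance and known to the decoder. The strings have total length $O(N)$.

\section{Coding Scheme}\label{sec:scheme}
\subsection{Inner layer}
For each round we build a tree. Each node $v$ carries a source and a \emph{stream} of $M_v$ bits. The root carries $V^{(i)}$ and the first $N_i$ bits of $\mathbf B_i$.

To \emph{split} a node with a kernel of size $\ell$, cut its stream into groups of $\ell$ bits and apply the kernel to each group. The $j$th outputs form the stream of the $j$th child. Fewer than $\ell$ bits are left over, and we freeze them.

The root is split with a kernel of size
\[
\ell_1=\lfloor\log(1/\eta)/\log(2q)\rfloor=\Theta(m).
\]
For any other node, take an estimate $\hat h$ with $|\hat h-h|\le\theta$. The node is a \emph{data leaf} if $\hat h\le2\theta$, a \emph{frozen leaf} if $\hat h\ge1-2\theta$, and \emph{active} otherwise. An active node at depth $k<K$ is split with a kernel of size $k+1$. At depth $K$ its stream is frozen. All kernels are independent, uniformly random invertible matrices.

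\begin{mylem}\label{lem:tree}
There is a number $J=2^{O(K)}/\eta$, independent of $N_0$, such that the following hold with probability at least $0.97$.
\begin{enumerate}
\item The trees together have at most $J$ nodes.
\item The active nodes at depth $K$ carry $2^{O(K)}\eta N$ bits in all.
\item The sum of $4^{{\rm depth}(v)}M_v$ over all active nodes is $O(N)$.
\end{enumerate}
\end{mylem}
\begin{IEEEproof}
Extend one tree by splitting every node down to depth $K$. It then has $\ell_1k!$ nodes at depth $k$. Let $a_k$ be the fraction of these with $\delta>\theta$, which includes all active ones. Such nodes have $\psi>1/\tau$, where $\tau=\log(8/\theta)=O(m)$.

Put $\lambda_k=c_2^k/\sqrt{k!}$. Below a node $V'$ of depth one, the expected average of $\psi$ at depth $k$ is at most $\lambda_k\psi(V')$, by~\eqref{eq:k1}. Markov's inequality gives
\[
\E\,a_k\le\E\min\{1,\tau\lambda_k\psi(V')\},
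\]
where $V'$ is a uniformly chosen child of the root. Hence $\E\,a_k\le\tau\lambda_k$. Using $\min\{1,x\}\le x^{1/4}$ and~\eqref{eq:k2}, we also get
\[
\E\,a_k\le c_2(\tau\lambda_k/\ell_1)^{1/4}=O(\lambda_k^{1/4}).
\]

The pruned tree has at most $1+\ell_1+\sum_{k<K}(k+1)\ell_1k!\,a_k$ nodes. By the first bound and $(K-1)!<\eta^{-2}$, this has mean $2^{O(K)}/\eta$. The first bound also gives $\E\,a_K\le2^{O(K)}\eta$. The second gives $\sum_k4^k\E\,a_k=O(1)$. The active nodes at depth $k$ carry at most $a_kN_i$ bits, and $\sum_iN_i=O(N)$. Sum over the rounds and apply Markov's inequality to each of the three totals.
\end{IEEEproof}

\subsection{Outer layer}
The data leaves hold the message bits. We protect each of them with a few checks, using expander decoding~\cite{ss} in its large-alphabet form~\cite{jxhc}. We include the proof because the running time must not depend on the rate. Let $d=2^{10}m$.

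\begin{mylem}\label{lem:checks}
For $M\le N$ there is a linear map $\mathsf H$ from $M$ bits to at most $Td^4$ bits such that any $x$ can be recovered from $\mathsf H(x)$ and any word $x'$ within distance $T$ of $x$. Evaluation and recovery take time $O(M+1)$. The random construction below succeeds with probability at least $1-\eta$.
\end{mylem}
\begin{IEEEproof}
Let $w=Td^2$. If $M\le wd$, take the identity. Otherwise pad $x$ with zeros and pack it into $\nu\le2M/d$ symbols of $d$ bits, with $w$ dividing $\nu$. A symbol occupies $O(1)$ words. Choose $d$ independent random partitions of the symbols into $w$ equal buckets. Let $\mathsf H$ list the sum modulo two of the symbols in each bucket. This takes time $O(\nu d)=O(M)$.

We require that every set of $t\le2T$ symbols meet at least $15dt/16$ buckets. Place its symbols one at a time in each partition. Given the past, each placement hits an occupied bucket with probability at most $2t/w$. So some set of size $t$ fails with probability at most
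\[
\Big[\frac{e\nu}t\Big(\frac{2^{17}t}w\Big)^{d/16}\Big]^t
=\Big[\frac{2^{17}e\nu}w\Big(\frac{2^{17}t}w\Big)^{d/16-1}\Big]^t.
\]
Here $2^{17}t/w\le\frac14$ and $\nu/w\le4^m$. The bracket is thus at most $\eta/2$, and the sum over $t$ is at most $\eta$.

The decoder computes the bucket sums of $x+x'$ and proceeds in steps. In one step, each symbol for which more than half of its buckets show the same nonzero value has that value added to it.

Let $\mathcal E$ be the set of wrong symbols, with $1\le|\mathcal E|\le T$. A symbol is correct after the step unless at least half of its buckets contain another member of $\mathcal E$. Let $\mathcal F$ be any set of at most $|\mathcal E|$ such exceptional symbols. By expansion, at most $d|\mathcal E\cup\mathcal F|/8$ incidences of $\mathcal E\cup\mathcal F$ lie in buckets containing two or more of its members. Hence $d|\mathcal F|/2\le d|\mathcal E|/4$. There are therefore at most $|\mathcal E|/2$ exceptional symbols, and each step halves the number of errors.

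A step need only inspect the at most $d|\mathcal E|\nu/w$ symbols in nonzero buckets. Finding a majority and updating the buckets costs $O(d)$ per symbol. All steps together cost $O(d^2T\nu/w)=O(\nu)$. We stop the decoder if it exceeds this time.
\end{IEEEproof}

Data leaves of equal length share one map, so at most $mK$ maps are needed. Pad the checks of all data leaves to
\[
r_0=\lceil J\rceil Td^4=2^{O(K)}\eta N
\]
bits. We send them separately using Spielman's codes~\cite{spielman}. These binary codes have constant rate and are constructible in polynomial time. They are encoded in linear time, and a fixed fraction of errors is corrected in linear time.

Since $C>0$, repeating one of two input letters a constant number of times conveys a bit with error probability below half that fraction. By Hoeffding's inequality, $O(r_0)$ channel uses then deliver all checks with error probability $2^{-\Omega(r_0)}\le\eta^T$. The remaining channel uses are the $N_0$ of Section~\ref{sec:shaper}. Thus
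\begin{equation}\label{eq:N0}
N-N_0=2^{O(K)}\eta N\le N/2 .
\end{equation}

\subsection{Encoder and decoder}
The encoder writes the message into the data leaves and computes their checks. It inverts the kernels from the leaves up to obtain the strings $\mathbf B_i$, and then runs the shaper.

The decoder first recovers the checks. It then follows the rounds of the shaper, with the same rule for aborting, and traverses each tree depth first. A node receives an approximate posterior $\hat p$ for each bit of its stream and returns the decoded stream. Posteriors are stored to
\[
b=\lceil\log(16\cdot5^KK!/\theta^2)\rceil=O(m)
\]
binary places. The nodes act as follows.
\begin{itemize}
\item A leaf whose stream is frozen returns the known bits.
\item A data leaf rounds each $\hat p$ to a bit and corrects the result by Lemma~\ref{lem:checks}.
\item The root reads the posteriors for its $j$th child from a table indexed by $(S^{\ell_1},U^{j-1})$.
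\item Any other split node treats the values $\hat p$ in a group as an exact product distribution. It computes the probability that $U_j=1$ given the decoded $U^{j-1}$ and rounds it to $b$ places. If this is undefined, it uses $\frac12$.
\end{itemize}

\section{Achieving Capacity}\label{sec:rate}
From now on, assume that the conclusions of Lemmas~\ref{lem:tree} and~\ref{lem:checks} hold.

\begin{mythm}\label{thm:rate}
The code has rate $R\ge C-2^{O(K)}\eta$.
\end{mythm}
\begin{IEEEproof}
Give each bit of a stream the weight $1-h$ of its node. By~\eqref{eq:chain}, splitting preserves the total weight of the bits that are not left over. By~\eqref{eq:levels} and~\eqref{eq:N0}, the roots have total weight at least
\[
N_0I(X{:}Y)-m(m\eta N+1)\ge N\big(C-2^{O(K)}\eta\big).
\]
A split leaves over fewer bits than it creates nodes. So at most $J\le2^{O(K)}\eta N$ bits are left over, where we used $N\ge\eta^{-2}$. Frozen leaves have weight at most $3\theta$ per bit, or $O(\theta N)$ in all. Active nodes at depth $K$ have total weight $2^{O(K)}\eta N$ by Lemma~\ref{lem:tree}. The remaining weight belongs to message bits, each of weight at most one.
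\end{IEEEproof}

\section{Reliability}\label{sec:rel}
We first control rounding. Suppose that the decoder is given the correct earlier bits. Then $\hat p$ is a function of the side information of the bit it describes.

\begin{mylem}\label{lem:round}
At every node other than a root, $\E|p-\hat p|\le\theta^2/16$.
\end{mylem}
\begin{IEEEproof}
For any two distributions $P,Q$ of a pair $(A,U)$ with $U$ binary, the triangle inequality gives
\[
\sum_aP(a)\,|P(1|a)-Q(1|a)|\le2\|P-Q\|_1 .
\]
The true and approximate product distributions of a group have $\|P-Q\|_1\le2\sum_i|p_i-\hat p_i|$. Applying a kernel and marginalizing cannot increase this distance. The largest mean error $e_k$ at depth $k$ therefore satisfies $e_1\le2^{-b}$ and $e_k\le4ke_{k-1}+2^{-b}$. Hence $e_k\le5^kk!\,2^{-b}$.
\end{IEEEproof}

\begin{mythm}\label{thm:rel}
For at least $99\%$ of the choices of the frozen bits, $\Pe\le2^{-N\eta^2}$.
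\end{mythm}
\begin{IEEEproof}
Let the message and the frozen bits be uniform. Kernels are bijections, so the strings $\mathbf B_i$ consist of independent uniform bits.

For the analysis, extend these strings and the sequence of channel positions indefinitely, and never abort. Every position reads fresh bits, so the positions are i.i.d. The successive undecided positions of round $i$ yield i.i.d.\ copies of $V^{(i)}$. Each stream therefore consists of i.i.d.\ copies of the source of its node. This experiment agrees with the real one unless the encoder aborts. By Hoeffding's inequality, that has probability at most $2me^{-m^2T}\le\eta^T$.

Suppose that there is no abort and the checks arrive correctly. Then the first decoding error must occur at a data leaf that is given the correct earlier bits and makes more than $T$ wrong hard decisions. With correct earlier bits, these decisions are independent. By Lemma~\ref{lem:round}, each is wrong with probability at most
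\[
\E\min\{p,1-p\}+2\E|p-\hat p|\le h/2+\theta^2/8\le2\theta .
\]
There are at most $J\le\eta^{-2}$ leaves. The probability that one of them makes more than $T$ errors is thus at most
\[
J\binom NT(2\theta)^T\le\eta^{-2}(2e\eta^8)^T\le\eta^T .
\]
Including the transmission of the checks, the mean error probability is at most $3\eta^T$. Markov's inequality finishes the proof, since $300\eta^T\le2^{-T}$.
\end{IEEEproof}

\section{Efficiency}\label{sec:eff}
Since $N\ge\eta^{-2}$, a string of $O(m)$ bits fits into $O(1)$ words.

\begin{myprop}\label{prop:time}
Encoding and decoding take time $O(N)$, using a description of $O(N)$ words.
\end{myprop}
\begin{IEEEproof}
The shaper keeps a list of undecided positions and spends constant time on each bit it reads. This costs $O(N)$.

At a root, multiplying a group by the kernel or its inverse takes $O(\ell_1)$ word operations. The table index is updated in constant time per bit. The roots therefore cost $O(N)$.

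At a split node of depth $k\ge1$, a group has $2^{k+1}$ possible values. Their probabilities are exact products occupying $O(k)$ words each. All conditional probabilities for the group are found in time $2^kk^{O(1)}=O(4^k)$. By Lemma~\ref{lem:tree}, these nodes cost $O(N)$ together.

The leaves cost $O(N+J)$ by Lemma~\ref{lem:checks}, and transmitting the checks costs $O(r_0)$. Both are $O(N)$.

Each root table has at most $(2q)^{\ell_1}\le1/\eta$ entries, and the kernels take $O(Jm^2)$ words. A check map takes $O(M)$ words, and the stream lengths in a tree decrease geometrically with depth. The frozen bits and Spielman's code take $O(N)$ words.
\end{IEEEproof}

\begin{myprop}\label{prop:constr}
If $\W$ has rational entries, the code can be sampled in time $N^{O(1)}$. With probability at least $0.9$ it has all the properties above.
\end{myprop}
\begin{IEEEproof}
There are $\eta^{-O(1)}$ candidates for the input distribution, so we can try them all. The root tables are computed directly.

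To estimate $h$ at a node, sample at most $\ell_1K!$ copies of the root source and compute $\hat p$ from the true earlier bits. Since $|\Hb(x)-\Hb(y)|\le2\sqrt{|x-y|}$, Lemma~\ref{lem:round} gives $|\E\Hb(\hat p)-h|\le\theta/2$. Average $\lceil\theta^{-3}\rceil$ independent samples. The complete trees have $\eta^{-O(1)}$ nodes, so by Hoeffding's inequality all estimates are within $\theta$ with probability at least $0.99$.

The other failure probabilities are $0.03$ for the kernels, $mK\eta\le0.01$ for the check maps, and $0.01$ for the frozen bits.
\end{IEEEproof}

As $K=O(m/\log m)$, Theorems~\ref{thm:rate} and~\ref{thm:rel} and the two propositions give our main result.

\begin{mythm}\label{thm:main}
For every DMC of capacity $C>0$ there is a constant $c$ with the following property. For all $0<\eta<1/c$ and all integers $N\ge\eta^{-2}$, there is a code of blocklength $N$ that satisfies~\eqref{eq:main} and is encoded and decoded in time $cN$. If the channel is rational, such a code is found in randomized time $N^{O(1)}$ with probability at least $0.9$.
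\end{mythm}

\section{The Price of Polarization}\label{sec:converse}
We state the converse for compression with side information. Implied constants are again absolute.

Consider $N$ copies of a source $V$ and a tree in which every node at depth $k-1$ is split with a kernel of size $\ell_k\le L$. The kernels may be nonlinear and may differ from node to node. The \emph{width} of the tree is its number $n=\prod_k\ell_k$ of leaves, and we assume that $n$ divides $N$.

\begin{mydef}
A \emph{successive code} compresses the stream of each leaf $v$ to $r_v$ bits by an arbitrary map. The streams are decoded in order. Each is estimated in an arbitrary way from its own $r_v$ bits, the side information $S^N$, and the streams decoded before it.
\end{mydef}

A polar channel code under successive cancellation, with uniformly random frozen bits, is such a code. In that case $n=N$ and $\sum_vr_v=N(1-R)$.

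A stream of $M$ bits needs redundancy proportional to $\sigma_v\sqrt M$. By~\eqref{eq:chain} and the triangle inequality,
\begin{equation}\label{eq:triangle}
\textstyle\sum_v\sigma_v\ge\sqrt n\,\sigma .
\end{equation}
We show that this inequality is loose by a constant factor at every scale. Write $s=\sqrt{h(1-h)}$. Then $s\le\sigma$ by Lemma~\ref{lem:mom}, and $\delta\le2s^2$.

\begin{mylem}\label{lem:step}
There are constants $\alpha,\epsilon\in(0,\frac14]$ and $A\ge1$ such that, for every source with $s>0$ and every kernel of size $\ell\ge As^{-6}$,
\[
Q:=\textstyle\sum_js_j^{1+\alpha}\ge(1+\epsilon)\sqrt\ell\,s .
\]
\end{mylem}
\begin{IEEEproof}
Let $\xi=(\Sigma-\ell h)/(\sigma\sqrt\ell)$ and $g_j=\E[\imath_j|S^\ell,U^{j-1}]$. The variable $g_j$ is the entropy of a bit, so it lies in $[0,1]$, and it has mean $h_j$. The martingale differences $\imath_j-g_j$ are orthogonal. Their second moments are at most $\sigma_j^2=O(s_j^{3/2})$. For any $\alpha\le\frac14$, \eqref{eq:chain} and the Cauchy--Schwarz inequality give
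\begin{equation}\label{eq:cov}
\sqrt\ell\,s\le\sqrt\ell\,\sigma=\E[\xi\Sigma]\le\textstyle\sum_j\E[\xi g_j]+O(\sqrt Q).
\end{equation}
We bound $\E[\xi g_j]$ in two ways.

First, $\E\,\xi^4\le3+O(1/(\ell\sigma^4))=O(1)$. H\"older's inequality, applied to $g_j$ or to $1-g_j$, gives $\E[\xi g_j]=O(s_j^{3/2})$. So there is a constant $s_0>0$ such that $\E[\xi g_j]\le\frac12s_j^{5/4}$ whenever $s_j\le s_0$.

Second, we use the mean central limit theorem~\cite{goldstein}. It couples $\xi$ to a standard normal variable $\Gamma$ so that
\[
\E|\xi-\Gamma|\le\E|\imath-h|^3/(\sigma^3\sqrt\ell)=O(A^{-1/2}).
\]
Among variables $g\in[0,1]$ of mean $h_j$, the quantity $\E[\Gamma g]$ is maximized by the indicator of a half-line. An indicator is not an affine function of $\Gamma$, so this maximum is strictly less than $s_j$. By continuity and compactness, it is at most $\gamma_0s_j$ on the range $s_j\ge s_0$, for some constant $\gamma_0<1$. On that range,
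\[
\E[\xi g_j]\le\gamma_0s_j+O(A^{-1/2}).
\]

Fix $\gamma_1$ with $\max\{\frac12,\gamma_0\}<\gamma_1<1$. For small enough $\alpha$ and large enough $A$, the two bounds give $\E[\xi g_j]\le\gamma_1s_j^{1+\alpha}$ for every $j$. Then~\eqref{eq:cov} reads $\sqrt\ell\,s\le\gamma_1Q+O(\sqrt Q)$. The left side is at least $\sqrt A$, so increasing $A$ proves the claim.
\end{IEEEproof}

\begin{mylem}\label{lem:sum}
There is a constant $\beta_0>0$ such that, for $L\ge2$ and $\beta=\beta_0/\log L$, every tree of width $n$ satisfies
\[
\textstyle\sum_v\sigma_v\ge\frac12\,n^{1/2+\beta}s^{1+\alpha}.
\]
\end{mylem}
\begin{IEEEproof}
We may assume $s>0$. Choose $\beta_0$ with $6\beta_0\le\alpha$ and $(2A)^{\beta_0}\le1+\epsilon$. Then
\begin{equation}\label{eq:beta}
\ell^\beta\le(1+\epsilon)s^{-\alpha}\quad\text{whenever }\ell\le LAs^{-6}.
\end{equation}
If $n<As^{-6}$, the claim follows from~\eqref{eq:triangle} and~\eqref{eq:beta}.

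Otherwise cut the tree at the first depth where its width $\ell$ reaches $As^{-6}$. Then $\ell\le LAs^{-6}$. The part above the cut is a single kernel of size $\ell$. Induction on the depth, applied to the subtrees below the cut, and Lemma~\ref{lem:step} give
\[
\textstyle\sum_v\sigma_v\ge\frac12(n/\ell)^{1/2+\beta}(1+\epsilon)\sqrt\ell\,s .
\]
Now apply~\eqref{eq:beta}.
\end{IEEEproof}

\begin{mythm}\label{thm:converse}
Let $\gamma=\beta_0/8$. For every source with $0<h<1$ there is a constant $c_V>0$ with the following property. Suppose that $0<\eta\le c_V$, $N\eta^2\ge2$ and $2\le L\le\eta^{-1/8}$. Then every successive code on a tree of width at least $\eta^{-1/8}$ with $\Pe\le2^{-N\eta^2}$ satisfies
\[
\frac1N\sum_vr_v\ge h+c_V\,\eta^{\,1-\gamma/\log L}.
\]
This remains true if nodes with $\delta\le\eta$ may be left unsplit.
\end{mythm}
\begin{IEEEproof}
Cut the tree at the first depth where the width $n$ reaches $\eta^{-1/8}$, so that $n\le\eta^{-1/4}$. The part below each new leaf is itself a compressor and decoder for that leaf. Put $M=N/n$ and $F=N\eta^2$.

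Given the correct earlier streams, each stream is decoded with error probability at most $2^{-F}$. Let $\Sigma_v$ be the sum of its $M$ independent information densities. For each value of the side information, at most $2^{r_v}$ words are decoded correctly. This gives the usual information-spectrum bound
\begin{equation}\label{eq:oneshot}
2^{-F}\ge\Pr[\Sigma_v\ge r_v+x]-2^{-x}\qquad(x>0).
\end{equation}

Suppose that $\sigma_v\ge1/n$. Divide the stream into $k=\lfloor F/2\rfloor\ge F/4$ groups, each of size at least $M/(2k)$. The Berry--Esseen error for a group is $O(n^{7/2}\eta)=O(\eta^{1/8})$. So each group exceeds its mean by a fifth of its standard deviation with probability at least $0.4$. By independence,
\[
\Pr\big[\Sigma_v\ge Mh_v+\sigma_v\sqrt{FM}/15\big]\ge0.4^k\ge1.6\cdot2^{-F}.
\]
Taking $x=F+1$ in~\eqref{eq:oneshot} yields
\[
r_v\ge Mh_v+\sigma_v\sqrt{FM}/15-2F .
\]

If $\sigma_v<1/n$, Chebyshev's inequality and~\eqref{eq:oneshot} with $x=2$ give
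\begin{equation}\label{eq:cheb}
r_v\ge Mh_v-2\sigma_v\sqrt M-2 .
\end{equation}
In both cases $r_v\ge Mh_v+\sqrt{FM}(\sigma_v/15-3/n)-2F$. Summing over $v$ and using Lemma~\ref{lem:sum}, we obtain
\[
\frac1N\sum_vr_v-h\ge\eta\Big(\frac{s^{1+\alpha}n^\beta}{30}-\frac3{\sqrt n}-2n\eta\Big).
\]
The last two terms vanish as $\eta\to0$, and $n^\beta\ge\eta^{-\gamma/\log L}$. This proves the bound.

Finally, continue any unsplit node by identity kernels. Its descendants have the same $h$ and the same $\sigma=O(\eta^{3/8})<1/n$. The bound~\eqref{eq:cheb} for its whole stream implies the sum of these bounds for the descendants, so the calculation is unchanged.
\end{IEEEproof}

Up to the rounding of stream lengths, each round of our scheme is a successive code of this kind. Its compressed bits are the frozen bits and the checks, and $L=O(\log(1/\eta))$.

The two directions also determine the order of the best scaling exponent. Consider a binary-input DMC with symmetric capacity $I$, and polar codes of length $N=\ell^k$ with a kernel of size $\ell$ chosen for each node. Let $\mu(\ell)$ be the infimum of those $\mu$ for which, for all large $k$, such a code has rate at least $I-N^{-1/\mu}$ and $\Pe\le\frac14$. Here decoding is by successive cancellation, and $\Pe$ is averaged over the frozen bits.

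\begin{mycor}\label{cor:mu}
If $0<I<1$, then $\mu(\ell)=2+\Theta(1/\log\ell)$ as $\ell\to\infty$, with absolute implied constants.
\end{mycor}
\begin{IEEEproof}
For the lower bound, apply Theorem~\ref{thm:converse} with $\eta=\sqrt{2/N}$ and $L=\ell$. For the upper bound, choose at each node a kernel for which $\sum_j\psi_j$ is at most its mean in~\eqref{eq:k1}. The leaves then satisfy $\sum_v\psi_v\le c_2^k\sqrt N$. Only $O(c_2^k\sqrt N\log N)$ of them have $\delta>N^{-2}$. Sending data on the leaves with $h\le N^{-2}$ gives $\Pe\le1/N$ and a gap $O(N^{-1/2+\log c_2/\log\ell}\log N)$.
\end{IEEEproof}

\section{Comparison with Earlier Schemes}\label{sec:comp}
Table~\ref{tab} evaluates Theorem~\ref{thm:main} at $\eta=N^{-(1-\pi)/2}$. Every pair with $\pi+2\rho<1$ is reached in linear time, and the constant stays bounded as the pair approaches the boundary. The earlier complexities count arithmetic operations on real numbers, whereas ours counts word operations. Theorem~\ref{thm:main} also covers constant $\eta$, where the error probability is exponentially small in $N$. For a fixed gap, the concatenated codes of~\cite{gi,bz} come with explicit error exponents, and we do not claim to improve those.

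\begin{table}[t]
\renewcommand{\arraystretch}{1.4}
\caption{Schemes for general DMCs. Here $\pi\in(0,1)$ and $\tau>0$ are fixed.}\label{tab}
\centering\scriptsize\setlength{\tabcolsep}{3pt}
\begin{tabular}{cccc}
\hline
&Gap to capacity&Error probability&Complexity\\
\hline
\cite{srdr}&$o(1)$&$2^{-N^\beta},\ \beta<\frac14$&$O(N\log N)$\\
\cite{hy}&$o(1)$&$2^{-N^\beta},\ \beta<\frac12$&$O(N\log N)$\\
\cite{wd}&$N^{-\rho},\ \rho<\frac{1-\pi}2$&$e^{-N^\pi}$&$O(N\log N)$\\
\cite{wang}&$N^{-\rho},\ \rho<\frac12$&$e^{-(\log N)^\tau}$&$O(N\log\log N)$\\
Here&$N^{-\frac{1-\pi}2+O(1/\log\log N)}$&$2^{-N^\pi}$&$O(N)$\\
\hline
\end{tabular}
\end{table}

The analysis in~\cite{fhmv} gives the scaling exponent $2+O(\log\log\ell/\log\ell)$ on the erasure channel, using a single kernel. Corollary~\ref{cor:mu} removes the factor $\log\log\ell$ on every binary-input channel, using kernels that depend on the node. A lower bound above $2$ was known for Ar{\i}kan's kernel~\cite{hau}. We know of no earlier one that holds for all kernels of a given size.

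\section{Discussion}\label{sec:disc}
We have shown that the tradeoff between rate and reliability near capacity can be attained in linear time, up to a factor $\eta^{-o(1)}$ in the gap. Successive decoding with small kernels must lose such a factor.

\subsection{Beyond successive decoding}
Exhaustive processing of a kernel takes time exponential in its size, so quasi-polynomial time allows kernels of size $(\log N)^{O(1)}$. At $\Pe=\frac14$, Theorem~\ref{thm:converse} then forces a gap of at least $N^{-1/2}2^{\Omega(\log N/\log\log N)}$. This is not a hardness result. It does not cover decoders that treat the streams jointly, or very large kernels with a fast special-purpose algorithm. On the erasure channel, for example, Gaussian elimination decodes random linear codes at gap $O(N^{-1/2})$. We do not know whether this gap is attainable in polynomial time on the binary symmetric channel.

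\subsection{Model and randomness}
The linear running time uses word operations and table look-up. We do not obtain Boolean circuits of linear size, since the posteriors have $\Theta(\log(1/\eta))$ bits. The encoder and decoder are deterministic, but the kernels, check maps and frozen bits are sampled. A deterministic polynomial-time construction with the same guarantees is left open.

\end{document}
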